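\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\M{\mathbb M}
\def\OW{\overline W}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[Approximation in energy of planar deformations]{On the approximation in energy\\ of planar elastic deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a planar deformation of finite elastic energy $\int_\Omega W(Du)$ is a limit, in energy, of diffeomorphisms and of piecewise affine homeomorphisms. The only assumption on the continuous density $W$ is the multiplicative bound
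\[
W(AFB)\leq C\,W(F)\qquad\text{whenever } |A^{\pm1}|,\,|B^{\pm1}|\leq2\,,
\]
which is the integrated form of Ball's conditions on the stress. No convexity, no coercivity and no particular form of $W$ is required.\par
It follows that, for all these energies, the planar displacement problem has no Lavrentiev gap between orientation preserving $W^{1,2}$ maps and bi-Lipschitz maps. The same construction approximates a bi-Sobolev homeomorphism together with its inverse, for every pair of finite exponents.
\end{abstract}

\maketitle

\section{Introduction}

Let $\M$ be the set of $2\times2$ matrices with positive determinant, endowed with the operator norm. The elastic energy of a map $u:\Omega\to\Delta$ between planar open sets is $\int_\Omega W(Du)$, where the density $W$ is defined on $\M$ and usually blows up as $\det F\to0$. The Sobolev norm of the inverse is itself an energy of this kind, since for a diffeomorphism with Jacobian $J_u>0$ one has
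\begin{equation}\label{inv}
\int_\Delta|Du^{-1}|^q=\int_\Omega\frac{|Du|^q}{J_u^{\,q-1}}\,.
\end{equation}
To compute minimizers with finite elements, or to know that the minimal energy does not depend on the function space, one has to approximate $u$ by regular maps which are still injective. This problem goes back to Ball and Evans (see~\cite{Ball01,Ball02}), and it can be posed at three levels. Here ``regular'' means a diffeomorphism, or a homeomorphism which is affine on each triangle of a locally finite triangulation.\\
{\bf Question~1.} Is every $W^{1,p}$ homeomorphism a $W^{1,p}$ limit of regular ones?\\
{\bf Question~2.} If moreover $u^{-1}\in W^{1,q}$, can the inverses be made to converge in $W^{1,q}$?\\
{\bf Question~3.} If $u$ has finite elastic energy, can the energies be made to converge?

In the plane, Question~1 was solved by Iwaniec, Kovalev and Onninen for $p>1$~\cite{IKO}, and by Hencl and Pratelli for $p=1$~\cite{HP}. There are extensions to Orlicz and rearrangement invariant norms~\cite{Cam,CGSS} and to monotone maps~\cite{IO}, and a solution in dimension three has recently been announced in~\cite{OAI}. These theorems give no lower bound on the Jacobians of the approximating maps. Question~2 was asked in~\cite[Question~4.2]{IKO}. Daneri and Pratelli~\cite{DP} settled both Questions~2 and~3 when $u$ is bi-Lipschitz, and Pratelli~\cite{P} settled Question~2 for $p=q=1$. The latter proof rests on the identity $\int|Du|=\int|Du^{-1}|$, which has no counterpart for other exponents. Question~3 is the one which matters in elasticity, and it cannot be taken for granted: Lavrentiev gaps occur in the plane under mixed boundary conditions~\cite{FHM}, and in the three-dimensional neo-Hookean model~\cite{BHMR}.

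We answer Question~3 in the plane for every continuous $W:\M\to(0,+\infty)$ such that
\begin{equation}\label{ball}
W(AFB)\leq C_W\,W(F)\qquad\text{for all }A,\,B,\,F\in\M\text{ with }|A^{\pm1}|,\,|B^{\pm1}|\leq2\,.
\end{equation}
If $W\geq0$ satisfies $|DW(F)F^T|+|F^TDW(F)|\leq C(1+W(F))$, then $1+W$ satisfies~(\ref{ball}) by the Gronwall Lemma. These are the conditions under which Ball derives the weak forms of the equilibrium equations in~\cite{Ball02}. The class~(\ref{ball}) is closed under sums, products and real powers. It contains all the positive Ogden-type sums of products of powers of the principal stretches, with exponents of either sign, as well as the powers of the distortion $|F|^2/\det F$ and, up to an additive constant, the logarithmic Hencky energy. In general its elements are not comparable with a sum $|F|^p+h(\det F)$, nor with any rank-one convex function.

A continuous surjection $u:\Omega\to\Delta$ will be called \emph{monotone} if $u^{-1}(C)$ is a continuum for every continuum $C\subseteq\Delta$, and $\R^2\setminus u^{-1}(C)$ is connected whenever $C$ is also convex. Every homeomorphism is monotone. A \emph{deformation} is a monotone map in $W^{1,1}_{\rm loc}(\Omega)$ which has $J_u>0$ almost everywhere and satisfies the Lusin $N$ property.

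\begin{maintheorem}[Approximation in energy]\label{A}
Let $W:\M\to(0,+\infty)$ be continuous and satisfy~(\ref{ball}), and let $u:\Omega\to\Delta$ be a deformation with $\int_\Omega W(Du)<+\infty$. Then there is a sequence of diffeomorphisms, and also one of piecewise affine homeomorphisms, $u_n$ from $\Omega$ onto $\Delta$, such that $u_n\to u$ uniformly, $Du_n\to Du$ locally in measure, and
\[
\int_\Omega|W(Du_n)-W(Du)|\longrightarrow0\,.
\]
If $u$ is a homeomorphism, then $u_n^{-1}\to u^{-1}$ uniformly. If $u$ extends continuously to $\partial\Omega$, then every $u_n$ has the same boundary values as $u$.
\end{maintheorem}

If $Du\in L^p$, one obtains $L^p$ convergence of the gradients as well, by adding $|F|^p$ to $W$. The $N$ property is automatic for $u\in W^{1,2}_{\rm loc}$. It cannot be omitted in general: for a homeomorphism of a bounded set, and $W$ superlinear in $\det F$, it follows from the conclusion. For the energies~(\ref{inv}), however, our construction needs neither the $N$ property nor the positivity of $J_u$, and it gives the full answer to Question~2.

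\begin{maintheorem}[Bi-Sobolev homeomorphisms, all exponents]\label{B}
Let $1\leq p,\,q<\infty$, and let $u:\Omega\to\Delta$ be a homeomorphism with $u\in W^{1,p}(\Omega)$ and $u^{-1}\in W^{1,q}(\Delta)$. Then there are diffeomorphisms, and also piecewise affine homeomorphisms, $u_n$ from $\Omega$ onto $\Delta$ with
\[
\|u_n-u\|_{L^\infty}+\|u_n^{-1}-u^{-1}\|_{L^\infty}+\|Du_n-Du\|_{L^p}+\|Du_n^{-1}-Du^{-1}\|_{L^q}\longrightarrow0\,.
\]
\end{maintheorem}

In the last result, the competitors are not assumed to be injective.

\begin{maintheorem}[Absence of a Lavrentiev gap]\label{C}
Let $W$ be as in Theorem~\ref{A}, let $\Omega$ be a bounded Lipschitz domain, and let $u_0$ be an orientation preserving bi-Lipschitz homeomorphism of $\R^2$. Then the infimum of $\int_\Omega W(Du)$ over
\[
\mathcal A=\big\{u\in u_0+W^{1,2}_0(\Omega;\R^2):\ J_u>0\text{ a.e.}\big\}
\]
equals the infimum over the bi-Lipschitz diffeomorphisms in $\mathcal A$. If $\Omega$ is a polygon and $u_0$ is piecewise affine on $\partial\Omega$, it also equals the infimum over the finitely piecewise affine homeomorphisms in $\mathcal A$.
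\end{maintheorem}

The exponent $2$ cannot be lowered, because of cavitation. Our method is two-dimensional, and it does not cover incompressible materials or densities of exponential growth.

The paper is organized as follows. Section~\ref{prelim} collects the known tools and describes the strategy. Section~\ref{ext} contains the main construction, a map from a polygon onto a disk with controlled gradient and prescribed Jacobian. In Section~\ref{convex} we show that $W$ can be replaced, locally and along the given $u$, by a convex function of $|F|$ and $\det F$. The three theorems are proved in Section~\ref{approx}.

\section{Preliminaries and known facts\label{prelim}}

We write $\lesssim$ and $\approx$ for estimates whose constants depend only on $C_W$ and on the constants in the hypotheses. A \emph{dyadic number} is an integer power of $2$, and $mD$ is the square or disk concentric with $D$ and $m$ times larger. The singular values of $F\in\M$ are $a(F)=|F|\geq b(F)$. A Jordan domain is \emph{fat} if it is the image of a disk under a map with bi-Lipschitz constant $\lesssim1$.

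By~(\ref{ball}), $W$ is comparable with the isotropic function $F\mapsto W(\diag(a(F),b(F)))$. We call $\OW$ the lamination convex envelope of the latter in $\M$. It is isotropic, it satisfies~(\ref{ball}), and it is convex along the rank-one segments of $\M$, hence continuous.

\begin{prop}\label{known}
The following facts hold.
\begin{enumerate}
\item[(i)] An $L$ bi-Lipschitz embedding of a circle extends to a $C(L)$ bi-Lipschitz map of the plane~\cite{Tu,JK}. In particular, a chord-arc curve bounds a fat domain.
\item[(ii)] A bounded simply connected domain $O$ is, up to a null set, a countable disjoint union of fat domains whose perimeters have sum $\lesssim\mathcal H^1(\partial O)$ (Jones~\cite{Jo}, see also~\cite{Bi}).
\item[(iii)] An orientation preserving bi-Lipschitz map of a bounded open set is a limit, uniformly and in every $W^{1,p}$ with $p<\infty$, together with its inverse, of diffeomorphisms with the same boundary values and equibounded bi-Lipschitz constants. If the set is polygonal and the boundary values are piecewise affine, the same holds with finitely piecewise affine homeomorphisms~\cite[Theorems~1.1 and~1.2]{DP}.
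\item[(iv)] Given $F\in\M$, a triangle $T$ and $\eps>0$, there is a bi-Lipschitz map $\varphi$ with $\varphi(x)=Fx$ on $\partial T$ and $\int_TW(D\varphi)\lesssim(\OW(F)+\eps)|T|$.
\end{enumerate}
\end{prop}

In~(iii), the integral of any continuous function of the gradient passes to the limit. Fact~(iv) is the usual realization of a finite laminate~\cite[Lemma~3.2]{MS}. The gradient stays in a compact subset of $\M$, so that $\varphi$ is bi-Lipschitz by~\cite{Ball81}.

The next two lemmas are also essentially known: see~\cite{DP,BK} for the first and~\cite{MP} for the second. We include the short proofs of the versions that we use.

\begin{lemma}\label{cutoff}
Let $S$ be a square of side at least $10^3\theta$, and let $\varphi:S\to\R^2$ be $L$ bi-Lipschitz with $|\varphi-{\rm id}|\leq\theta$. Then there is a bi-Lipschitz map $\tilde\varphi$ which equals $\varphi$ on $\partial S$, equals the identity at distance at least $10\theta$ from $\partial S$, and satisfies $|\tilde\varphi-{\rm id}|\lesssim\theta$ and $|(D\tilde\varphi)^{\pm1}|\leq C(L)$.
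\end{lemma}
\begin{proof}
Let $\theta=1$ and let $S'$ be the inner square. Choose points $p_j\in\partial S'$ at distance at least $50$ from the corners, with consecutive points between $100$ and $400$ apart along $\partial S'$. Let $q_j$ be a point of $\varphi(\partial S)$ nearest to $p_j$. The segment $[p_j,q_j]$ has length at most $11$ and ends at distance at least $9$ from $S'$, so it leaves $S'$ at a definite angle. Moreover, $q_j$ is a nearest point of $\varphi(\partial S)$ for every point of this segment. Consider the map which equals $\varphi$ on $\partial S$, equals the identity on $\partial S'$, and sends $[p_j,\varphi^{-1}(q_j)]$ affinely onto $[p_j,q_j]$. By these observations it is $C(L)$ bi-Lipschitz on the boundary of each of the fat regions into which $S\setminus S'$ is divided. We extend it by Proposition~\ref{known}(i).
\end{proof}

\begin{lemma}\label{smooth}
An orientation preserving piecewise affine homeomorphism $v:\Omega\to\Delta$ can be turned into a diffeomorphism $\tilde v$ onto $\Delta$ by a modification which is, locally, as small as we wish and supported as close to the edges as we wish. The local bounds on $|(D\tilde v)^{\pm1}|$ do not depend on these choices.
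\end{lemma}
\begin{proof}
Near an edge, up to translations, $v(x)=Fx+c\,(x\cdot n)_+$. Replace $(x\cdot n)_+$ by $\omega\,\chi(x\cdot n/\omega)$. Here $\chi$ is smooth and convex with $\chi(t)=t_+$ for $|t|\geq1$, while $\omega>0$ is a smooth function along the open edge, with small derivative, which vanishes linearly at the endpoints and is linear near them. The gradient stays close to the rank-one segment $[F,F+c\otimes n]\subseteq\M$. Near a vertex the new map has the form $r\rho(\theta)e^{i\phi(\theta)}$, with $\phi'>0$. Interpolate linearly between $(\log\rho,\phi)$ and $(0,\theta)$, slowly as a function of $\log r$. This operation commutes with dilations, so it can be done in an arbitrarily small disk with the same bounds. The result is a proper local diffeomorphism of degree one, hence a diffeomorphism.
\end{proof}

For a map $u$, we call $\Omega_+$ the set where $u$ is differentiable with $J_u>0$.

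\begin{lemma}\label{mono}
Let $u\in W^{1,1}_{\rm loc}(\Omega)$ be monotone.
\begin{enumerate}
\item[(a)] If $C\subseteq\Delta$ is compact and convex, and $u^{-1}(C)$ contains a Jordan curve, then it contains the domain enclosed by the curve.
\item[(b)] If $D$ is a square of side $s$ and $u(2D)$ lies in a disk contained in $\Delta$, then $s\diam u(D)\lesssim\int_{2D}|Du|$.
\item[(c)] Let $\overline B(y,2\varrho)\subseteq\Delta$. If $B(x,r)\subseteq u^{-1}(\overline B(y,\varrho))$ and $\overline B(x,mr)\not\subseteq u^{-1}(B(y,2\varrho))$, then
\[
\int_{B(x,2mr)\cap u^{-1}(B(y,2\varrho))}|Du|\geq c(m)\,r\varrho\,.
\]
\item[(d)] The map $u$ is differentiable a.e., each point of $\Omega_+$ is a whole fiber of $u$, and $\int_AJ_u=|u(A)|$ for every Borel set $A\subseteq\Omega_+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Property~(a) holds because $\R^2\setminus u^{-1}(C)$ is connected and unbounded. It gives $\diam u(D)\leq\int_{\partial(tD)}|Du|$ for a.e. $t\in(1,2)$, whence~(b).

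For~(c), let $\psi=\min\{|u-y|,3\varrho/2\}$, extended by $3\varrho/2$ outside $\Omega$. Some path joins $\overline B(x,mr)$ to infinity outside $u^{-1}(\overline B(y,3\varrho/2))$. Hence $\psi$ takes the value $3\varrho/2$ on each circle $\partial B(x,r')$ with $mr<r'<2mr$. If each of these circles also contains a point where $\psi\leq5\varrho/4$, we integrate $|D\psi|$ along the circles. Otherwise $\psi>5\varrho/4$ on one of them, and we integrate along the rays joining it to $\partial B(x,r)$.

The differentiability follows from~(b) and the Stepanov Theorem. A point of $\Omega_+$ is isolated in its fiber, which is connected. The last claim is then the area formula.
\end{proof}

We can now describe the strategy. As in~\cite{DP,HP,P}, the approximating map will be affine on most of the squares where $u$ is almost affine. The real task is to bound its energy on the remaining set by a fixed multiple of the energy of $u$. To do so, we tile $\Delta$ and replace the preimage of each tile $Q$ by a polygon $X_Q$, whose perimeter, suitably weighted, is controlled by the energy. Then we discard $u$ and build a new map from $X_Q$ onto $Q$. The area constraint is encoded in the weight through a Lagrange multiplier, and all the constants have to be independent of the shape of $X_Q$.

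\section{Extensions with prescribed Jacobian\label{ext}}

We will open up a polygon along two interlaced trees, so as to obtain a rectangle in which the area is distributed as we want, and then close the rectangle again. Describing a planar map by such a pair of trees is a classical idea in combinatorics and probability~\cite{Mul,DMS}. What we need is a quantitative way of closing it, which is based on the following height function. For an edge $\gamma$ of a rooted tree $T$, let $T_\gamma$ be the union of $\gamma$ and of everything beyond it.

\begin{lemma}\label{tree}
Let $T$ be a finite rooted tree, and let $\nu$ be a finite non-atomic measure on $T$ with full support. Then there is a continuous $g:T\to[0,1]$, equal to $1$ at the root and strictly decreasing away from it, such that $g_\#\nu$ is uniform on $[0,1]$, and $g$ is affine with respect to $\nu$ on each edge $\gamma$, with slope at most $1/\nu(T_\gamma)$.
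\end{lemma}
\begin{proof}
If $g=h$ at the initial vertex of $\gamma$, let $g$ decrease along $\gamma$ with slope $h/\nu(T_\gamma)$. By induction from the leaves, the image of the restriction of $\nu$ to $T_\gamma$ is uniform on $[0,h]$.
\end{proof}

\begin{lemma}\label{fill}
Let a Jordan polygon $X$ be divided into finitely many fat polygons $P_i$, of perimeters $\lambda_i$. Let $\bigcup\partial P_i$ be divided into segments, called links, which meet only at their endpoints, and assume that links with a common endpoint have comparable lengths. Let $J_0>0$ and $\beta_i\geq0$ satisfy
\begin{equation}\label{mass}
J_0|X|+\sum\nolimits_i\beta_i\lambda_i\approx1\,.
\end{equation}
Let $f$ be an orientation preserving homeomorphism of $\partial X$ onto the unit circle, with constant speed $|f'|\gtrsim\beta_i+J_0|\gamma|$ on each link $\gamma\subseteq\partial X\cap\partial P_i$. Then there are a bi-Lipschitz extension $v$ of $f$ to $X$ and a function $t:X\to(0,+\infty)$ such that, on each $P_i$,
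\begin{align}\label{fillest}
|Dv|\lesssim\frac1t\,,&&J_v\approx J_0+\frac{\beta_i}t\,,&&\int_{P_i}\frac1t\lesssim\lambda_i\,,&&t\gtrsim\min_{\gamma\subseteq\partial P_i}|\gamma|\,.
\end{align}
\end{lemma}
\begin{proof}
\emph{Step I. The cells.} A \emph{cell of size $t$} is the image of a square of side $t$ under a chart with bi-Lipschitz constant $\lesssim1$. By a radial reparametrization, we may always assume that the chart has constant speed on each side.

Identify $P_i$ with a disk by a bi-Lipschitz map which preserves the arclength on the boundary. Cut off a \emph{ring} along the boundary, whose radial thickness is affine along each link and, at each endpoint, is a small fixed multiple of the shorter of the two adjacent links. The radii through the endpoints divide the ring into cells, one of size $|\gamma|$ for each link $\gamma$. The rest of $P_i$, which we call the \emph{core}, is fat. Let $d$ be the length of a longest link of $\partial P_i$. By Proposition~\ref{known}(i), we can identify the core with a trapezoid $\{d\leq x_1\leq2^md,\ |x_2|\leq x_1\}$, where $m\geq1$ and $2^md\approx\lambda_i$, so that the short base is the inner side of the cell of that link. The lines $x_1=2^jd$ divide the core into cells of sizes $t_j=2^jd$, $1\leq j\leq m$.

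On a cell of $P_i$ we let $t$ be its size, and we set $w=\beta_i+J_0t$. The sizes of the cells of $P_i$ have sum $\approx\lambda_i$. This gives the last two estimates in~(\ref{fillest}) and, by~(\ref{mass}),
\begin{equation}\label{tw}
\sum\nolimits_{\rm cells}tw\approx1\,.
\end{equation}
Call \emph{adjacent} two ring cells with a common side, two consecutive core cells, and the first cell of a core together with the ring cell at its short base. Adjacent cells have comparable sizes, and the adjacency graph is connected. Fix a spanning tree of this graph. A side is \emph{open} if it corresponds to an edge of this tree, and \emph{closed} otherwise.

\emph{Step II. Opening the polygon.} Divide the square of each chart into eight triangles $OMC$, where $O$ is the center, $M$ is the midpoint of a side, and $C$ is an endpoint of that side. We regard each triangle as a quadrilateral with a \emph{ridge side}, an opposite \emph{valley side}, and two lateral sides, as follows. If the side containing $M$ is open, the ridge side is $OM$ and the valley side is $NC$, where $N$ is the midpoint of $MC$. If it is closed, the ridge side is $ON$, where $N$ is the midpoint of $OM$, and the valley side is $MC$.

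In $X$, the ridge sides form a tree $\mathcal R$. The valley sides form a graph $\mathcal V$, namely the union of the boundaries of the cells minus the middle halves of the open sides. Since the cells are joined along a tree, $\overline X\setminus\mathcal V$ is an open disk. Thus $\mathcal V$ consists of $\partial X$ and of finitely many disjoint trees, each attached to $\partial X$ at one point, which we take as its root. The quadrilaterals, joined along their lateral sides, form a single cycle going around $\mathcal R$. We cut this cycle along the lateral side which ends at the midpoint $z_0$ of a link of $\partial X$, and we take the other endpoint of this side as the root of $\mathcal R$.

We obtain in this way a parametrization $\pi:[0,1]\times[-1,1]\to\overline X$, with variables $(\sigma,h)$. The curve $\pi(\cdot,-1)$ walks around $\mathcal R$, while $\pi(\cdot,1)$ runs once along $\partial X$, positively, and walks around each attached tree. To each quadrilateral we assign a column of width proportional to $tw$, and we use on it a fixed bi-Lipschitz model, rescaled to the column, with constant speed on the four sides. By~(\ref{tw}), on each cell we have $w\lesssim1/t$ and
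\begin{align}\label{sh}
|\nabla h|\lesssim\frac1t\,,&&|\nabla\sigma|\lesssim w\,,&&|\nabla\sigma\wedge\nabla h|\approx\frac wt\,.
\end{align}

\emph{Step III. The heights.} Let $\nu$ be the image of $d\sigma$ on $\mathcal R$ and on $\mathcal V$, and let $g$ be given on each tree by Lemma~\ref{tree}. Write $f=f(z_0)e^{2\pi i\ell}$, with $\ell$ increasing from $0$ to $1$ along $\partial X$. Define $H_-=1+g$ on $\mathcal R$. Define $H_+=3-\ell$ on $\partial X$, and $H_+=1+(2-\ell(z))g$ on the tree attached at $z\in\partial X$. We regard $H_\pm$ as continuous functions of $\sigma$, so that $H_+(0)=3$ and $H_+(1)=H_-(0)=H_-(1)=2$. We claim that, on each column,
\begin{equation}\label{slope}
|H_\pm'|\lesssim\frac1{tw}\,.
\end{equation}
Equivalently, the derivative of $H_\pm$ with respect to the arclength of the ridge or valley side is $\lesssim1/t$.

On $\partial X$ this holds because $f$ has constant speed on a link of length $t$. On a side shared by two quadrilaterals of comparable sizes, $\nu$ is comparable with a constant multiple of the arclength, and the slope of $g$ is at most the reciprocal of the measure of that side; so the claim holds again.

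There remain the closed sides on the boundary of a core, where a large cell may face many small ones. They lie on an arc $\Sigma\subseteq\mathcal V$, namely the boundary of the core minus the middle half of its short base. Let $z$ be a point of a closed side of the $j$-th core cell, interior to an edge $\gamma$ of the tree $T\supseteq\Sigma$. The ring cell at $z$ has size at most $d$, so $\nu$ has density $\approx w_j=\beta_i+J_0t_j$ at $z$. Now $T_\gamma$ contains one of the two components of $\Sigma\setminus\{z\}$. Each of these contains a valley side of the core cell number $\max\{j-1,1\}$, so $\nu(T_\gamma)\gtrsim t_jw_j$. The derivative at $z$ is therefore $\lesssim1/t_j$, which is enough for both cells. This proves~(\ref{slope}).

Let us now set, for $-2\leq y\leq3$,
\begin{align*}
\xi(\sigma,y)=\big|\{\sigma'\in[0,\sigma]:\,-H_-(\sigma')\leq y\leq H_+(\sigma')\}\big|\,,&&\zeta(y)=\xi(1,y)\,.
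\end{align*}
The image of $d\sigma$ under $H_-$ is uniform on $[1,2]$. Under $H_+$, each attached tree $T$ contributes a uniform measure on an interval $[1,c]$ with $c\geq2$, thus of density at most $\nu(T)$. The curve $\partial X$ contributes a measure on $[2,3]$ of density $\approx w/|f'|\lesssim1$. Consequently $\xi$ and $\zeta$ have Lipschitz constants $\lesssim1$. Moreover, $\zeta$ vanishes exactly at $-2$ and at $3$, and
\begin{equation}\label{zeta}
\zeta(y)\geq\min\{1,2-|y|\}\,.
\end{equation}

\emph{Step IV. Closing the rectangle.} Let $y=hH_+(\sigma)$ for $h\geq0$ and $y=hH_-(\sigma)$ for $h\leq0$. Define $Z(\sigma,h)=(\xi(\sigma,y),y)$, a map onto $D=\{(\xi,y):\,-2\leq y\leq3,\ 0\leq\xi\leq\zeta(y)\}$. Its Jacobian is $H_\pm\in[1,3]$. By~(\ref{sh}) and~(\ref{slope}), the map $Z\circ\pi^{-1}$ has gradient $\lesssim1/t$ and Jacobian of modulus $\approx w/t=J_0+\beta_i/t$.

Two distinct points $(\sigma,h)$ and $(\sigma',h')$ with $h,\,h'\geq0$ have the same image under $Z$ exactly when $h=h'=1$, $H_+(\sigma)=H_+(\sigma')$, and $H_+$ does not exceed this value between $\sigma$ and $\sigma'$. Since $H_+$ decreases strictly along $\partial X$ and away from the roots, this happens exactly when $\pi(\sigma,1)=\pi(\sigma',1)$, the pair $\{\sigma,\sigma'\}=\{0,1\}$ excepted. The same argument applies to $h\leq0$ and $\mathcal R$. Thus $Z$ makes the same identifications as $\pi$, except that the sides $\sigma=0$ and $\sigma=1$ still have to be glued. In $D$, this gluing is
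\begin{equation}\label{glue}
(\zeta(y),y)\sim(0,p(y))\quad\text{for }|y|\leq2\,,\qquad p(y)=\max\{y,3y/2\}\,.
\end{equation}
The point of $\partial X$ with parameter $\ell$ corresponds to $(\zeta(3-\ell),3-\ell)$.

The set $D$ may have a thin spike at the top, but the gluing removes it. Let $\delta(y)=(2-|y|)_+/4$, so that $\delta\leq\zeta/2$ by~(\ref{zeta}). Cut off from $D$ the part $\{|y|\leq2,\ \xi\geq\zeta-\delta\}$, and attach it to the left side by the map $(\xi,y)\mapsto(\xi-\zeta(y),p(y))$. We get the set
\[
\big\{-\delta(p^{-1}(y))\leq\xi\leq\zeta(y)-\delta(y)\big\}\,,
\]
which lies between two Lipschitz graphs and has width $\approx\min\{y+2,3-y\}$. The map which preserves $y$ and is affine on horizontal segments sends it onto the triangle $\{0\leq\xi\leq\min\{y+2,3-y\}\}$, with bi-Lipschitz constant $\lesssim1$. The right side at height $y\in[-2,2]$ still has to be glued to the left side at height $p(y)$, as in~(\ref{glue}). The quotient is now one fixed polyhedral disk. We map it onto the unit disk by a fixed bi-Lipschitz map with constant speed on the boundary, followed by an isometry.

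The composition is a homeomorphism $v$, equal to $f$ on $\partial X$ for the right choice of the isometry, and it satisfies~(\ref{fillest}). It is Lipschitz with Jacobian bounded from below, hence bi-Lipschitz.
\end{proof}

To apply this lemma we need a decomposition into fat pieces of small total perimeter. Whitney squares would lose a logarithmic factor, and this is why we use the theorem of Jones.

\begin{lemma}\label{lattice}
Let $O$ be a bounded simply connected domain whose boundary lies on the lines of a square lattice. Then $O$ can be divided into fat polygons, each a union of lattice squares, whose perimeters have sum $\lesssim\mathcal H^1(\partial O)$.
\end{lemma}
\begin{proof}
Assume that the lattice has unit side, and let $O_j=\varphi_j(B(0,r_j))$ be the domains of Proposition~\ref{known}(ii). Fix a large constant $c$. If $r_j>3c$, let $\mathcal G$ be the graph formed by the sides of the squares which meet $\varphi_j(\partial B(0,r_j-c))$. The path distance in $\mathcal G$ is comparable with the Euclidean one. Take a shortest cycle in $\mathcal G$ with odd winding number around $\varphi_j(0)$. It is simple, and no path in $\mathcal G$ between two of its points is shorter than both arcs joining them, since otherwise one of the two resulting cycles would be a better competitor. Hence the cycle is chord-arc, and it bounds a fat polygon $P_j$ with $\varphi_j(B(0,r_j-2c))\subseteq P_j\subseteq O_j$. The part of $O$ not covered by these polygons has area $\lesssim\sum r_j\lesssim\mathcal H^1(\partial O)$, and we divide it into unit squares.
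\end{proof}

We say that a Jordan polygon $X$ is \emph{graded} if $\partial X$ is divided into \emph{edges} $e$, each a side of a dyadic square, such that
\begin{align}\label{graded}
|e|\lesssim|e'|+\dist(e,e')\quad\text{for all }e,\,e'\,,&&\sum\nolimits_e|e|^2\lesssim|X|\,.
\end{align}
A function $\Phi:[0,+\infty)\times(0,+\infty)\to[0,+\infty)$ is \emph{admissible} if it is convex and
\[
\Phi(a',J')\lesssim\Phi(a,J)\qquad\text{whenever }a'\leq2a\text{ and }J/2\leq J'\leq2J\,.
\]
Given $\Lambda>0$, a \emph{weight} for $(\Phi,\Lambda)$ is a positive nondecreasing function $\kappa$ on $(0,+\infty)$, with $\kappa(2\rho)\lesssim\kappa(\rho)$, such that for every $\rho$ there are $a\geq\rho$ and $J>0$ with
\begin{equation}\label{weight}
\Phi(a,J)+\Lambda J\leq a\,\kappa(\rho)\,.
\end{equation}

\begin{prop}\label{room}
Let $\Phi$ be admissible, let $\kappa$ be a weight for $(\Phi,\Lambda)$, let $X$ be a graded polygon, and let $Q$ be a fat polygon with $\diam Q\approx\mu$. Let $f:\partial X\to\partial Q$ be an orientation preserving homeomorphism which has, on each edge $e$, constant speed
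\begin{equation}\label{speed}
|f'|\gtrsim\frac{\kappa(\mu/|e|)}\Lambda+\frac{\mu|e|}{|X|}\,.
\end{equation}
Then $f$ has a bi-Lipschitz extension $v:X\to Q$ with $|Dv|\lesssim\mu/\min|e|$, $J_v\gtrsim\mu^2/|X|$, and
\[
\int_X\Phi(|Dv|,J_v)\lesssim\Lambda\mu^2+|X|\,\Phi\Big(0,\frac{\mu^2}{|X|}\Big)\,.
\]
\end{prop}
\begin{proof}
Dilating both polygons by the same dyadic factor, we may assume $\mu=1$. We may also replace $Q$ by the unit disk. Integrating~(\ref{speed}) gives $\sum_e|e|\kappa(1/|e|)\lesssim\Lambda$.

We select the scales at which $\kappa$ doubles. Let $t_0$ be the dyadic number in $[\diam X,2\diam X)$, and write $\kappa_k=\kappa(1/t_k)$. Given $t_k>\min|e|$, let $t_{k+1}$ be the largest dyadic number in $[\min|e|,t_k)$ with $\kappa_{k+1}\geq2\kappa_k$, or $\min|e|$ if there is none. The process stops at $t_n=\min|e|$, and we set $t_k=t_n$ for $k>n$. Notice that $\kappa_{k+1}\lesssim\kappa_k$.

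For $k\leq n$, let $E_k$ be the union of the edges with $|e|\leq t_k$, and let $U_k$ be the union of the closed dyadic squares $D$ of side $t_k$ such that $5D$ meets $E_k$. Set $U_k=\emptyset$ for $k>n$. In the maximum norm, $U_k$ lies between the $2t_k$- and the $3t_k$-neighborhood of $E_k$. Therefore
\begin{align}\label{buffer}
X\subseteq U_0\,,&&\dist(U_{k+1},\R^2\setminus U_k)\geq t_{k+1}\,.
\end{align}
For each square $D$ of $U_k$, the set $7D\cap\partial X$ has length $\gtrsim t_k$, and by~(\ref{graded}) it lies on edges of length at most $Ct_k$. Hence, calling $L_k$ the total length of the edges with $|e|\leq Ct_k$, the set $U_k$ consists of $\lesssim L_k/t_k$ squares.

For each such $D$, consider the open set $X\cap{\rm int}\,D\setminus U_{k+1}$. Its boundary lies on the lattice of side $t_{k+1}$. Its complement is connected, because every component of $U_{k+1}$ meets $\partial X$, so its components are simply connected. We divide them by Lemma~\ref{lattice}, and we call the resulting polygons \emph{pieces of generation $k$}. Their perimeters have sum $\lesssim L_k+L_{k+1}\lesssim L_k$. The pieces $P_i$ of all the generations divide $X$. Since the $\kappa_k$ grow geometrically, except possibly at the last step,
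\begin{equation}\label{cost}
\sum_i\kappa_{k(i)+2}\,\lambda_i\lesssim\sum_{k=0}^n\kappa_kL_k=\sum_e|e|\sum_{k\leq n:\,Ct_k\geq|e|}\kappa_k\lesssim\sum_e|e|\,\kappa(1/|e|)\lesssim\Lambda\,,
\end{equation}
where $k(i)$ is the generation of $P_i$.

The corners of the pieces and the endpoints of the edges divide $\bigcup\partial P_i$ into segments $I$. The function $s(x)=\min_I(|I|+\dist(x,I))$ is $1$-Lipschitz and at most $|I|$ on $I$. So we can cut these segments into links of length $\approx s$, and adjacent links are then comparable. A segment shorter than $t_{k+2}$ has an endpoint outside $t_{k+2}\mathbb Z^2$, and such an endpoint belongs to $U_{k+2}$. By~(\ref{buffer}), it follows that $s\geq t_{k+2}$ on the pieces of generation $k$.

Choose $(a_k,J_k)$ as in~(\ref{weight}) for $\rho=1/t_{k+2}$. For a piece of generation $k$ set $\beta_i=J_k/a_k\leq\kappa_{k+2}/\Lambda$, and let $\bar J=1/|X|$ play the role of $J_0$ in Lemma~\ref{fill}. Then~(\ref{mass}) follows from~(\ref{cost}). An edge $e$ which meets a piece of generation $k$ has $|e|\leq Ct_k$, so $\beta_i\lesssim\kappa(1/|e|)/\Lambda$, and~(\ref{speed}) gives the required bound on $|f'|$. Lemma~\ref{fill} now provides $v$ and $t$, and the two pointwise bounds follow.

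Finally, on a piece of generation $k$ we have $a_kt\gtrsim1$. Thus $\theta=c/(a_kt)$ is at most $1/2$ for a small constant $c$, and
\[
(1-\theta)(0,\bar J)+\theta(a_k,J_k)\approx\Big(\frac1t,\ \bar J+\frac{\beta_i}t\Big)
\]
in each coordinate. Since $\Phi$ is admissible, we deduce $\Phi(|Dv|,J_v)\lesssim\Phi(0,\bar J)+\kappa_{k+2}/t$. We conclude by integrating and using~(\ref{fillest}) and~(\ref{cost}).
\end{proof}

\section{Reduction to convex densities\label{convex}}

The construction above needs a convex function of $(|F|,\det F)$. In this section we obtain one by adding to $\OW$ a function of the determinant. The added term need not be bounded by $W$ pointwise, but its integral along $u$ is controlled by the energy.

\begin{prop}\label{major}
Let $u$ be a deformation, and let $B$ be a closed disk with $6B\subseteq\Delta$. Then there is an admissible $\Phi$ such that
\begin{align*}
\OW(F)\lesssim\Phi(|F|,\det F)\quad\forall F\in\M\,,&&\int_{u^{-1}(B)}\Phi(|Du|,J_u)\lesssim\int_{u^{-1}(5B)}W(Du)\,.
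\end{align*}
\end{prop}

We say that $F$ \emph{has level $\tau$} if $b(F)\leq\tau\leq a(F)$. The next lemma, which is related to M\"uller's estimate for Jacobians~\cite{Mu}, says that a deformation cannot reach very large or very small dilations without crossing all the intermediate levels. We write $G=u^{-1}(B)$, $a=a(Du)$, $b=b(Du)$ and, for a large constant $C$,
\[
Z_\tau=u^{-1}(5B)\cap\{a\geq\tau/C,\ b\leq C\tau\}\,.
\]

\begin{lemma}\label{levels}
There is a dyadic number $\tau_0$ such that $n_\tau\lesssim\int_{Z_\tau}|Du|$ for every dyadic $\tau$, where
\begin{align*}
n_\tau=\frac1\tau\int_{G\cap\{b>4\tau\}}J_u\quad\text{if }\tau\geq\tau_0\,,&&n_\tau=\tau\,\big|G\cap\{a<\tau\}\big|\quad\text{if }\tau<\tau_0\,.
\end{align*}
\end{lemma}
\begin{proof}
Let $R$ be the radius of $B$, let $d=\diam G$, and choose $R/d<\tau_0\leq2R/d$. Fix $x\in\Omega_+$ in the set which defines $n_\tau$, and let $y=u(x)$. We claim that there are $r,\,s>0$, with $s\approx\tau r$ and $s\leq4R$, such that
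\begin{equation}\label{box}
\int_{B(x,2r)\cap u^{-1}(B(y,s))}|Du|\gtrsim\tau r^2\,.
\end{equation}

Suppose that $\tau<\tau_0$. The inclusion $\overline B(x,r)\subseteq u^{-1}(B(y,\tau r))$ holds for small $r$, and it fails for $r=R/\tau\geq d$. So for some $r\leq R/\tau$ it fails at $r$ and holds at $r/2$, and Lemma~\ref{mono}(c) gives~(\ref{box}).

Suppose that $\tau\geq\tau_0$. The inclusion $u^{-1}(\overline B(y,4\tau r))\subseteq B(x,r)$ holds for small $r$, because $b(x)>4\tau$ and the left side is connected. It fails for $r=R/(2\tau)<d/2$, because the left side then contains $G$. Choose $r\leq R/(2\tau)$ such that it fails at $r$ and holds at $r/2$. Every circle $\partial B(x,r')$ with $r/2<r'<r$ then meets $u^{-1}(\overline B(y,4\tau r))$. If it leaves $u^{-1}(B(y,8\tau r))$, its part inside this set has an image of length at least $4\tau r$. Otherwise, by Lemma~\ref{mono}(a), the convex hull of its image contains $u(B(x,r'))\supseteq B(y,2\tau r)$, and the length is again at least $4\tau r$. Integrating in $r'$ gives~(\ref{box}) with $s=8\tau r$.

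In~(\ref{box}), the points with $a<\tau/C$ contribute $\lesssim\tau r^2/C$. At the points with $b>C\tau$ we have $a\leq J_u/(C\tau)$, so they contribute $\lesssim s^2/(C\tau)$. For $C$ large, (\ref{box}) therefore remains true when the integral is restricted to $Z_\tau$. We conclude by the Vitali covering lemma, applied to the disks $B(x,2r)$ if $\tau<\tau_0$, and to the disks $B(y,s)$, together with Lemma~\ref{mono}(d), if $\tau\geq\tau_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{major}]
In this proof $\sigma$ and $\tau$ are dyadic. Set
\[
\omega(\sigma)=\inf\Big\{\frac{\OW(F)}{|F|}:\ F\text{ has level }\sigma\Big\}\,,
\]
\[
\Theta_\tau(J)=\sum_{\sigma\geq\tau}\frac{\omega(\sigma)}\sigma(J-\sigma^2)_++\sum_{\sigma<\tau}\frac{\omega(\sigma)}\sigma(\sigma^2-J)_+\,.
\]
The functions $\Theta_\tau$ are nonnegative, and any two of them differ by an affine function. Let $\Theta=\Theta_{\tau_0}$, and define
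\[
\Phi(a,J)=\inf\sum\nolimits_i\theta_i\big(\OW(F_i)+\Theta(\det F_i)\big)\,,
\]
the infimum being over the finite convex combinations with $\sum\theta_i|F_i|\geq a$ and $\sum\theta_i\det F_i=J$. Clearly $\Phi$ is convex. If $J'\approx\det F$, then $\Theta(J')\lesssim\Theta(\det F)+\OW(F)$, because the terms with $\sigma^2\approx\det F$ are $\lesssim\sigma\omega(\sigma)\lesssim\OW(F)$. Taking the $F_i$ diagonal and multiplying them by $\diag(2,J'/(2J))$, we see that $\Phi$ is admissible.

\emph{Step I. The integral bound.} It is enough to estimate $\int_G\Theta(J_u)$. We have $J_u>\sigma^2$ only if $a>\sigma$, and $J_u<\sigma^2$ only if $b<\sigma$. At a given point, the terms with $b/4\leq\sigma\leq a$ have $\omega(\sigma)\lesssim W(Du)/a$, so their sum is
\[
\lesssim\frac{W(Du)}a\Big(\sum_{\sigma\geq b/4}\frac{ab}\sigma+\sum_{\sigma\leq a}\sigma\Big)\lesssim W(Du)\,.
\]
The integral of the other terms is at most $\sum_\sigma\omega(\sigma)n_\sigma$. Now $n_\sigma$ is at least halved at each step away from $\tau_0$, both in the range $\sigma\geq\tau_0$ and in the range $\sigma<\tau_0$. Moreover, $W(Du)\geq c\,\omega(\sigma)|Du|$ on $Z_\sigma$. By Lemma~\ref{levels}, for every $\lambda>0$,
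\[
\sum_{\omega(\sigma)>\lambda}n_\sigma\leq4\sup_{\omega(\sigma)>\lambda}n_\sigma\lesssim\int_{u^{-1}(5B)\cap\{W(Du)>c\lambda|Du|\}}|Du|\,.
\]
Integrating in $\lambda$, we get $\sum\omega(\sigma)n_\sigma\lesssim\int_{u^{-1}(5B)}W(Du)$.

\emph{Step II. Changing the level of a matrix.} Up to rotations, the matrices of level $\sigma$ are those of the form
\begin{equation}\label{tri}
\begin{pmatrix}\sigma&z\\0&J/\sigma\end{pmatrix},\qquad z\geq0\,,\ J>0\,.
\end{equation}
Matrices with the same first column are rank-one connected, so $\OW$ is convex in $(z,J)\in\R\times(0,+\infty)$. It is also even in $z$. Taking $\sqrt J$ in place of $\sigma$, we see that $\OW$ is nondecreasing in $|F|$ when $\det F$ is fixed.

We now use a staircase of laminates, in the spirit of~\cite{Fa}. Set
\begin{align*}
\alpha(\sigma)=\inf\{\OW(F):\,a(F)=\sigma\}\,,&&\alpha^*(\sigma)=\inf\Big\{\frac{\OW(F)}{\det F}:\,b(F)=\sigma\Big\}\,.
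\end{align*}
We claim that
\begin{align}\label{stair}
\alpha(2\sigma)\leq\alpha(\sigma)+C\sigma\omega(\sigma)\,,&&\alpha^*(\sigma/2)\leq\alpha^*(\sigma)+C\,\frac{\omega(\sigma)}\sigma\,.
\end{align}
Let $|F|=\sigma$ and $\eps>0$. By~(\ref{ball}) there is a matrix $S$ of level $\sigma$ with $|S|\geq2\sigma$ and $\OW(S)\lesssim|S|(\omega(\sigma)+\eps)$. Write $F$ and $S$ as in~(\ref{tri}), and choose $\theta\in[0,1]$ such that $(1-\theta)F+\theta S$ has norm $2\sigma$. All the entries are nonnegative, so $\theta|S|\leq2\sigma$, and convexity gives the first inequality. The second one is the first applied to $\OW(F^{-1})\det F$. Indeed, this function is again isotropic and rank-one convex, it satisfies~(\ref{ball}), and its function $\omega$ takes at $1/\sigma$ the value $\omega(\sigma)$.

\emph{Step III. The pointwise bound.} Let $F\in\M$ and $J=\det F$. Take a competitor $(\theta_i,F_i)$ for $\Phi(|F|,J)$, and write $J_i=\det F_i$. Choose $\tau$ with $\tau^2/4<J\leq\tau^2$. Then $\Theta_\tau(J)=0$, and so
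\begin{equation}\label{shift}
\sum\theta_i\Theta_\tau(J_i)=\sum\theta_i\Theta(J_i)-\Theta(J)\leq\sum\theta_i\Theta(J_i)\,.
\end{equation}
We replace each pair $(\theta_i,F_i)$ by a pair $(\theta_i',F_i')$ in which $F_i'$ has level $\tau$. There are three cases.

If $a(F_i)<\tau/4$, we iterate~(\ref{stair}) starting from the dyadic number in $[2a(F_i),4a(F_i))$. This gives $\alpha(\tau)\lesssim\OW(F_i)+\Theta_\tau(J_i)$. We take $F_i'$ almost optimal for $\alpha(\tau)$, and $\theta_i'=\theta_i$.

If $b(F_i)>4\tau$, we start from the dyadic number in $(b(F_i)/4,b(F_i)/2]$, and we find $J_i\,\alpha^*(\tau)\lesssim\OW(F_i)+\Theta_\tau(J_i)$. We take $F_i'$ almost optimal for $\alpha^*(\tau)$, and $\theta_i'=\theta_iJ_i/\det F_i'\leq\theta_iJ_i/\tau^2$.

In the remaining case, we take for $F_i'$ a multiple of $F_i$ by a factor in $[1/4,4]$, and $\theta_i'=\theta_i$.

The matrices of the first kind contribute at most $\tau^2/16$ to $\sum\theta_iJ_i$. Those of the second kind have total weight at most $1/16$. Each of these two kinds contributes at most $\tau/4$ to $\sum\theta_i|F_i|$, while $|F_i'|\geq\tau$ for all $i$. It follows that
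\begin{align*}
\sum\theta_i'\approx1\,,&&\sum\theta_i'\det F_i'\approx J\,,&&\sum\theta_i'|F_i'|\gtrsim|F|\,.
\end{align*}
Write the $F_i'$ as in~(\ref{tri}) with $\sigma=\tau$, and let $F'$ be their average with weights proportional to $\theta_i'$. Then $\det F'\approx J$ and, the entries being nonnegative, $|F'|\gtrsim|F|$. By Step~II, (\ref{ball}) and~(\ref{shift}), up to an arbitrarily small error,
\[
\OW(F)\lesssim\OW(F')\lesssim\sum\theta_i'\,\OW(F_i')\lesssim\sum\theta_i\big(\OW(F_i)+\Theta(J_i)\big)\,.
\]
Taking the infimum ends the proof.
\end{proof}

\section{Approximation of planar deformations\label{approx}}

Let $u\in W^{1,1}_{\rm loc}(\Omega)$ be monotone, and assume that $\Omega_+$ is dense and that $Du=0$ a.e. outside $\Omega_+$. Every deformation has these properties. Fix a bounded, positive, $\frac1{100}$-Lipschitz function $\mu$ on $\Delta$ with $\mu\leq\dist(\cdot,\partial\Delta)/100$.

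Divide $\Delta$ into the maximal dyadic squares whose side is at most the minimum of $\mu$ on the square. Where four squares meet, cut off the four corners by a small diamond, whose half-diagonal is one tenth of the smallest of the four sides. We get a tiling of $\Delta$ by convex fat polygons, the \emph{tiles}. In its skeleton every vertex has degree three, the edges have length $\approx\mu$, they meet at angles of at least $\pi/2$, and disjoint edges are $\gtrsim\mu$ apart. For a tile $Q$ with center $y_Q$, let $\mu_Q=\mu(y_Q)$ and $B_Q=\overline B(y_Q,2\mu_Q)$. The disks $5B_Q$ have bounded overlap.

Fix a small absolute constant $\eps$. Let $\mathcal D$ be the family of the maximal dyadic squares $D$ such that
\begin{align}\label{mesh}
5D\subseteq\Omega\,,&&\diam u(5D)\leq\eps\min\nolimits_{5D}\mu\circ u\,.
\end{align}
These squares tile $\Omega$, and we call $s_D$ their sides. If $D'\in\mathcal D$ meets $3D$, then $s_{D'}>s_D/16$, since otherwise the parent of $D'$ would satisfy~(\ref{mesh}). Hence the squares $2D$ have bounded overlap, and every Jordan polygon which is a finite union of squares of $\mathcal D$ is graded, its edges being those of the mesh. We call a tile $Q$ \emph{$L$-regular} if $\diam u^{-1}(5B_Q)\leq L\mu_Q$ and $s_D\geq\mu_Q/L$ for every $D\in\mathcal D$ meeting $u^{-1}(B_Q)$.

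\begin{prop}\label{bounded}
For every tile $Q$, let $\Phi_Q$ be admissible, with a constant independent of $Q$, and let $0<E_Q<+\infty$ satisfy $\int_{\Omega_+\cap u^{-1}(B_Q)}\Phi_Q(|Du|,J_u)\lesssim E_Q$. Then there is a locally bi-Lipschitz homeomorphism $v$ of $\Omega$ onto $\Delta$ with the following properties. Each $X_Q=v^{-1}(Q)$ is a polygon, $v$ is piecewise affine on $\partial X_Q$, $u(X_Q)\subseteq B_Q$, $|u(X_Q)|\approx\mu_Q^2$, and
\begin{equation}\label{main}
\int_{X_Q}\Phi_Q(|Dv|,J_v)\lesssim E_Q+|X_Q|\,\Phi_Q\Big(0,\frac{\mu_Q^2}{|X_Q|}\Big)\,.
\end{equation}
If $Q$ is $L$-regular, then $|(Dv)^{\pm1}|\leq C(L)$ on $X_Q$.
\end{prop}
\begin{proof}
\emph{Step I. The weights.} Fix a tile $Q$. Let $\psi=|Du|$ on $u^{-1}(B_Q)$ and $\psi=0$ elsewhere, and set
\begin{align*}
\Lambda_Q=\frac{E_Q}{\mu_Q^2}\,,&&\kappa_Q(\rho)=\frac{E_Q}{\|\psi\|_{L^1}}+\inf_{a\geq\rho,\,J>0}\frac{\Phi_Q(a,J)+\Lambda_QJ}a\,.
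\end{align*}
Then $\kappa_Q$ is a weight for $(\Phi_Q,\Lambda_Q)$. Testing the infimum with $(|Du|,J_u)$ and using Lemma~\ref{mono}(d), we find $\int\kappa_Q(\psi)\psi\lesssim E_Q$. The weak type estimate for the maximal function gives
\[
\int_{\{M\psi>\lambda\}}\psi\leq\int_{\{\psi>\lambda\}}\psi+\lambda|\{M\psi>\lambda\}|\lesssim\int_{\{\psi>\lambda/2\}}\psi\,.
\]
Integrating against $d\kappa_Q(\lambda)$, we obtain $\int\kappa_Q(M\psi)\psi\lesssim E_Q$.

Let $\mathcal D_Q$ be the family of the $D\in\mathcal D$ with $\dist(u(D),Q)\leq3\eps\mu_Q$. For these squares $M\psi\gtrsim\mu_Q/s_D$ on $2D$. Indeed, if $\diam u(D)\geq\eps\mu_Q/10$, this follows from Lemma~\ref{mono}(b). Otherwise it follows from Lemma~\ref{mono}(c), with $y\in u(D)$ and $\varrho=\eps\mu_Q/10$, because the parent of $D$ violates~(\ref{mesh}). Using Lemma~\ref{mono}(b) once more,
\begin{equation}\label{average}
\sum_{D\in\mathcal D_Q}s_D\,\kappa_Q\Big(\frac{\mu_Q}{s_D}\Big)\diam u(D)\lesssim\int\kappa_Q(M\psi)\psi\lesssim E_Q\,.
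\end{equation}

\emph{Step II. The polygons.} Around each vertex $p$ of the tiling we choose a circle, with radius between $\eps\mu(p)$ and $2\eps\mu(p)$. For each edge $[p,q]$ we choose a translate in the normal direction, by at most $\eps\mu(p)/2$; it meets the circles around $p$ and $q$. If the radius or the translation is chosen at random, the curve meets a given $u(D)$ with probability $\lesssim\diam u(D)/\mu(p)$. At most four tiles touch a given vertex or edge. By~(\ref{average}) and the Chebyshev inequality, we can therefore choose each curve $\gamma$ so that, for each of these tiles $Q$,
\begin{equation}\label{choice}
\sum_{D:\,u(D)\cap\gamma\neq\emptyset}s_D\,\kappa_Q\Big(\frac{\mu_Q}{s_D}\Big)\lesssim\frac{E_Q}{\mu_Q}=\Lambda_Q\mu_Q\,.
\end{equation}

Let $\mathcal G$ be the graph formed by the boundaries of the squares whose images meet the chosen curves. Since preimages of continua are continua, the squares associated with a circle, or with any part of a segment, give a connected subgraph. Pick a mesh vertex $z_p$ in the subgraph of the circle around $p$. For each edge $[p,q]$, cut the translated segment into short parts and pass through their subgraphs in order. After erasing the loops, we get a simple path in $\mathcal G$ from $z_p$ to $z_q$, whose image under $u$ follows $[p,q]$ monotonically, up to an error $C\eps\mu$. Split this path into two halves, at a mesh vertex whose image is $C\eps\mu$-close to the midpoint of $[p,q]$.

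Halves belonging to different vertices of the tiling are disjoint, apart from the splitting points. The three halves ending at $z_p$ can meet only at points whose images are $C\eps\mu$-close to $p$, and their union contains a tripod joining the three splitting points. These tripods give an embedding $g$ of the skeleton of the tiling into $\mathcal G$, with $|u\circ g-{\rm id}|\leq C\eps\mu$.

Let $X_Q$ be the Jordan polygon bounded by $g(\partial Q)$. By Lemma~\ref{mono}(a), $X_Q\subseteq\Omega$ and $u(X_Q)$ lies in the $C\eps\mu_Q$-neighborhood of $Q$. For $\eps$ small, no other edge of the embedded skeleton can then lie in $X_Q$, so $X_Q$ is a face. Let $Q^-$ be the open set of the points of $Q$ at distance more than $C\eps\mu_Q$ from $\partial Q$. The curve $u\circ g(\partial Q)$ winds once around $Q^-$, and the fibers of $u$ are connected, so $u^{-1}(Q^-)\subseteq X_Q$. In particular, the faces $X_Q$ are distinct and $|u(X_Q)|\approx\mu_Q^2$. Computing the degree at the image of a point of $\Omega_+\cap u^{-1}(Q^-)$, we see that $g$ preserves the orientation of $\partial Q$. The union of the closures of the $X_Q$ is closed in $\Omega$ by local finiteness. It is also open, because each edge has one of these faces on either side. Hence the graded polygons $X_Q$ tile $\Omega$, and~(\ref{choice}) gives
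\begin{equation}\label{perim}
\sum_{e\subseteq\partial X_Q}|e|\,\kappa_Q\Big(\frac{\mu_Q}{|e|}\Big)\lesssim\Lambda_Q\mu_Q\,.
\end{equation}

\emph{Step III. The map.} Let $I$ be the edge between two tiles $Q_1$ and $Q_2$. We let $v$ send $g(I)$ onto $I$, with constant speed on each mesh edge $e$, proportional to
\[
\frac{|I|}{\mathcal H^1(g(I))}+\sum_{Q=Q_1,Q_2}\Big(\frac{\kappa_Q(\mu_Q/|e|)}{\Lambda_Q}+\frac{\mu_Q|e|}{|X_Q|}\Big)\,.
\]
By~(\ref{perim}) and~(\ref{graded}), the factor of proportionality is $\approx1$. So~(\ref{speed}) holds on every $\partial X_Q$, and Proposition~\ref{room} gives an extension with all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Fix $\eta>0$. By the theorems of Lusin and Egorov, there is a compact set $K\subseteq\Omega_+$ on which $Du$ is continuous and $u$ is uniformly differentiable, and such that $\int_{\Omega_+\setminus K}W(Du)<\eta$. Fix a function $\mu_0\leq\eta$ with the properties required of $\mu$. If $u$ is a homeomorphism, we take $\mu_0$ so small that $\diam u^{-1}(B(y,20\mu_0(y)))\leq\eta$ for every $y$. We use $\mu=\min\{\mu_0,\delta\}$, where $\delta$ will be chosen very small, depending on a large integer $N$.

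Let $\Phi_Q$ be given by Proposition~\ref{major} for the disk $B_Q$, let $E_Q=\int_{u^{-1}(5B_Q)}W(Du)$, and let $v$ be given by Proposition~\ref{bounded}. By the $N$ property, $\int_{X_Q}J_u=|u(X_Q)|\approx\mu_Q^2$. So the Jensen inequality bounds the last term of~(\ref{main}) by $C\int_{X_Q}\Phi_Q(0,J_u)\lesssim E_Q$, and we obtain
\begin{equation}\label{local}
\int_{X_Q}\OW(Dv)\lesssim\int_{u^{-1}(5B_Q)}W(Du)\,.
\end{equation}
Call a tile \emph{near} if $\dist(u^{-1}(5B_Q),K)\leq5N\delta$, and \emph{far} otherwise. Let $Y$ be the union of the polygons $X_Q$ of the near tiles.

On the polygon of a far tile we apply Proposition~\ref{known}(iii), then~(iv) on each triangle, and then~(iii) again. This makes $v$ finitely piecewise affine there, without changing it on $\partial X_Q$, and now~(\ref{local}) holds with $W$ in place of $\OW$. The sets $u^{-1}(5B_Q)$ of the far tiles miss $K$ and have bounded overlap, so
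\begin{equation}\label{far}
\int_{\Omega\setminus Y}W(Dv)\lesssim\eta\,.
\end{equation}

We now consider $Y$. Let $C_K$ denote constants which may depend on $K$, but not on $N$ or $\delta$. For fixed $N$, on the disks of radius $O(\delta)$ centered in $K$, the map $u$ differs from its first-order expansion by $o(\delta)$. Since the sets $u^{-1}(5B_Q)$ are connected, for small $\delta$ all the near tiles are $C_K$-regular. Hence $|(Dv)^{\pm1}|\leq C_K$ on $Y$, and $|Y\setminus K|\to0$ as $\delta\to0$.

Take a grid of side $N\delta$. For each of its squares $S$ which meets $K$, let $A_S$ be the first-order expansion of $u$ at a point $x_S\in S\cap K$. Then $3S\subseteq Y$, and $|v-A_S|\leq5\delta$ on $3S$. For $N$ large, $v(3S)$ thus contains the convex hull of $v(S)$, so $v$ is $C_K$ bi-Lipschitz on $S$. Applying Lemma~\ref{cutoff} to $A_S^{-1}\circ v$, we modify $v$ inside $S$ so that $v=A_S$ except on a fraction $C_K/N$ of $S$, while still $|(Dv)^{\pm1}|\leq C_K$. Since $Du$ is continuous on $K$, it follows that
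\begin{equation}\label{near}
\limsup_{\delta\to0}\bigg(\int_K|Dv-Du|+\int_Y|W(Dv)-W(Du)|\bigg)\leq\frac{C_K}N\,.
\end{equation}
We choose first $N$ and then $\delta$ so that the quantity in parentheses is less than $\eta$. Proposition~\ref{known}(iii), applied to the interior of $Y$, makes $v$ piecewise affine there too, with an arbitrarily small error.

By~(\ref{far}) and~(\ref{near}), $\int_\Omega|W(Dv)-W(Du)|\lesssim\eta$. Since $W>0$, the sets $K$ exhaust $\Omega$ locally in measure as $\eta\to0$, and this gives the convergence of the gradients in measure. The inclusions $u(X_Q)\subseteq B_Q$ give $|v-u|\leq5\mu_0\circ u$, because the modifications on $Y$ move points by at most $C_K\delta$. In the same way, $|v^{-1}-u^{-1}|\leq2\eta$ if $u$ is a homeomorphism. The bound on $|v-u|$ also yields the claim on the boundary values, since $u$ is proper. Finally, Lemma~\ref{smooth} turns $v$ into a diffeomorphism, with arbitrarily small errors in all these estimates.
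\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Working on each component of $\Omega$, with summable errors, we may assume that $u$ preserves the orientation. For a bi-Sobolev homeomorphism, $Du=0$ a.e. where $J_u=0$ (see~\cite{HK06} or~\cite[Section~3]{P}). So $u$ satisfies the standing assumptions of this section. The same fact for $u^{-1}$ shows that $Du^{-1}=0$ a.e. outside $u(\Omega_+)$. Let
\begin{align*}
\Phi(a,J)=a^p+a^qJ^{1-q}\,,&&W(F)=\Phi(|F|,\det F)\,,&&W(0)=0\,.
\end{align*}
By the area formula, $\int_AW(Du)=\int_A|Du|^p+\int_{u(A)}|Du^{-1}|^q$ for every Borel set $A\subseteq\Omega$. The function $\Phi$ is admissible and $\Phi(0,\cdot)=0$. Thus, taking $\Phi_Q=\Phi$, the estimate~(\ref{local}) follows directly from~(\ref{main}), with no use of Section~\ref{convex} or of the $N$ property.

We construct $v$ as in the previous proof. By~(\ref{far}) and the choice of $K$, the integrals of $|Du|^p$ and $|Dv|^p$ over $\Omega\setminus K$ are $\lesssim\eta$ for small $\delta$. The same is true for the integrals of $|Du^{-1}|^q$ and $|Dv^{-1}|^q$ over $\Delta\setminus u(K)$. Here we use that $|(Dv)^{\pm1}|\leq C_K$ on $Y$, and that $|Y\setminus K|$ and $|v(Y)\setminus u(K)|$ tend to $0$.

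On $K$ and on $u(K)\subseteq v(Y)$, all four gradients are bounded by $C_K$. Outside sets of measure at most $C_K/N+o(1)$, we have there $Dv=Du(x_S)$ and $Dv^{-1}=Du(x_S)^{-1}$. By the continuity of $Du$ on $K$, these differ from $Du$ and $Du^{-1}$ by $o(1)$ as $\delta\to0$. We conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $u\in\mathcal A$ have finite energy, and extend it by $u_0$ to $\R^2$. A $W^{1,2}_{\rm loc}$ map with positive Jacobian is continuous and has the $N$ property~\cite{HK14}. Its fibers are connected, by the argument of~\cite{Ball81}. Indeed, if $U$ is bounded and open and $y\in u(U)\setminus u(\partial U)$, the integral formula for the degree gives $\deg(u,U,y)\geq1$, while the total degree is $1$. Being proper and onto, $u$ then has connected preimages of connected sets, so it is monotone on $\R^2$.

Let $\phi_s$ be the flow of a smooth, compactly supported vector field which points strictly inward along $\partial\Omega$. Set $\psi_s=u_0\circ\phi_s\circ u_0^{-1}$ and $u_s=\psi_s\circ u\circ\phi_s^{-1}$. Then $u_s=u_0$ outside $\phi_s(\Omega)\subset\subset\Omega$. The maps $\psi_s$ are uniformly bi-Lipschitz, and $D\psi_s$ tends to the identity in measure as $s\to0$. Since $J_u>0$ a.e., the same holds for $D\psi_s\circ u$. By~(\ref{ball}) and dominated convergence,
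\[
\int_\Omega W(Du_s)=\int_{\phi_s^{-1}(\Omega)}W\big(D\psi_s(u)\,Du\,(D\phi_s)^{-1}\big)J_{\phi_s}\longrightarrow\int_\Omega W(Du)\,.
\]
We may therefore assume that $u=u_0$ near $\partial\Omega$. Every point outside $\Omega$ is then isolated in its fiber, hence it is the whole fiber. So $u$ is a deformation of $\Omega$ onto $\Delta=u_0(\Omega)$.

We repeat the proof of Theorem~\ref{A} with one change. The tiles close to $\partial\Delta$ are $L$-regular, with $L$ depending only on $u_0$. On the polygons $X_Q$ contained in a thin neighborhood of $\partial\Omega$, we keep the map $v$ of Proposition~\ref{bounded} unchanged. There $|(Dv)^{\pm1}|\leq C(L)$, so the energy is less than $\eta$ if the neighborhood is thin enough. Only finitely many polygons remain. Hence $Dv$ and $Dv^{-1}$ are bounded, and $v$, extended by $u_0$, is a bi-Lipschitz map of the plane whose energy in $\Omega$ is within $C\eta$ of that of $u$. Proposition~\ref{known}(iii), applied in $\Omega$, gives both claims.
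\end{proof}

\end{document}
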